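\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
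\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Res}{Res}

\title{Inequalities forcing moment maps to be flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Nakajima asked whether the zero fiber of the moment map of a symplectic representation is a complete intersection whenever the associated gauge theory is good or ugly. We show that it is, for every complex reductive group and every symplectic representation. Under the same hypothesis, the scheme-theoretic Higgs branch is a normal variety of the expected dimension with symplectic singularities. For representations of cotangent type we also prove a partial converse. The main step is to read the hypothesis as a statement about a Minkowski difference of two zonotopes.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a complex reductive group, possibly disconnected, with Lie algebra $\fg$ and maximal torus $T$. Let $(M,\omega)$ be a finite-dimensional symplectic representation of $G$. Its moment map is
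\[
\mu: M\to \fg^*, \qquad \mu(m)(x)=\tfrac12\,\omega(xm,m).
\]
We write
\[
N=\mu^{-1}(0),\qquad X=\Spec \C[N]^G,\qquad d=\dim M-2\dim G,
\]
or $N(G,M)$, $X(G,M)$ and $d(G,M)$ when the pair varies. Both $N$ and $X$ carry their natural scheme structures. The Poisson scheme $X$ is the symplectic reduction, or Higgs branch, and $d$ is its expected dimension. For a general pair, $N$ can have excess dimension and $X$ can be reducible or non-reduced.

Given a representation $U$ and a one-parameter subgroup $\lambda$, let $h_U(\lambda)$ be the sum of the positive weights of $\lambda$ on $U$, counted with multiplicity.

\begin{definition}\label{def:nondeg}
Set $\zeta(\lambda)=h_M(\lambda)-2h_{\fg}(\lambda)$. For $\lambda\in X_*(T)$ this reads
\[
\zeta(\lambda)=\frac12\sum_{\chi}|\langle\lambda,\chi\rangle|-\sum_{\alpha}|\langle\lambda,\alpha\rangle|,
\]
where $\chi$ runs over the weights of $M$ and $\alpha$ over all roots. The pair $(G,M)$ is \emph{non-degenerate} if $\zeta(\lambda)>0$ for every nontrivial $\lambda$.
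\end{definition}

The name is taken from Bertoloni Meli, Koshikawa and Leake \cite{BKL}. In our notation, they consider a graded semisimple Lie algebra, with $G$ the group in degree $0$ and $M$ the cotangent bundle of the piece of degree $2$. They prove that this pair is non-degenerate exactly when the grading comes from a distinguished unipotent orbit, and they interpret the inequalities by means of a Minkowski difference of zonotopes.

The same function occurs in three-dimensional gauge theory, where $\zeta(\lambda)/2$ is the dimension of a monopole operator. Non-degenerate pairs are the \emph{good or ugly} theories of Gaiotto and Witten \cite{GW}, that is, the theories with conical Coulomb branch. Nakajima noticed that this condition resembles Crawley-Boevey's flatness criterion for quivers \cite{CB01}, and asked whether it is equivalent to $N$ being a complete intersection of dimension $\dim M-\dim G$ \cite[\S2(iv)]{Nak1}. In \cite{Nak2} he found that one direction fails, tested the other on examples, and posed it as a question \cite[\S3]{Nak2}: \emph{does non-degeneracy imply that $N$ is a complete intersection of dimension $\dim M-\dim G$?}

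Our main result answers this question and also describes the quotient.

\begin{theorem}\label{thm:main}
Let $(G,M)$ be non-degenerate.
\begin{enumerate}
\item The moment map is flat, and $N$ is a complete intersection of dimension $\dim M-\dim G$.
\item The scheme $X$ is reduced, irreducible and normal of dimension $d$. It has rational singularities, and its Poisson bracket is symplectic on the smooth locus.
\end{enumerate}
\end{theorem}

In particular $\dim M\geq 2\dim G$. We record some further consequences.

\begin{corollary}\label{cor:main}
Let $(G,M)$ be non-degenerate. Then a general point of $M$ has finite stabilizer, and $X$ is Gorenstein with symplectic singularities. If $K\subset G$ is a maximal compact subgroup with normalized Haar measure, then
\[
\sum_{k\geq0}\dim \C[X]_k\,t^k=\int_K\frac{\det(1-t^2g\mid\fg)}{\det(1-tg\mid M)}\,dg .
\]
\end{corollary}

\begin{proof}
A flat map is dominant, so $d\mu$ is surjective at a general point, and this means that the stabilizer is finite. The top power of the symplectic form trivializes the canonical sheaf of the Cohen--Macaulay variety $X$. A rational Gorenstein variety with a symplectic form on its smooth locus has symplectic singularities \cite[Theorem 6]{Nam}. The integral is the Molien--Weyl formula applied to the Koszul resolution of $\C[N]$.
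\end{proof}

For representations of cotangent type, the direction that fails can be repaired by asking more of $N$.

\begin{theorem}\label{thm:converse}
Let $M=V\oplus V^*$ for a representation $V$. If $N$ is a complete intersection of dimension $\dim M-\dim G$ with rational singularities, then $(G,M)$ is non-degenerate.
\end{theorem}

Example \ref{ex:sharp} shows that neither part of Theorem \ref{thm:main} survives if we only assume $\zeta\geq0$.

\begin{remark}
The closest earlier results that we know are as follows. For quivers, flatness is decided by \cite{CB01}, and Zhou \cite{Zhou} showed that it implies reducedness of $X$. As noted in the introduction of \cite{Zhou}, an example of Choy shows that this implication fails for other groups. For general $G$, Herbig, Schwarz and Seaton \cite{HSS20} and Fu and Liu \cite{FL} prove that $X$ has symplectic singularities when $M=V\oplus V^*$ and $V$ is $2$-large. That hypothesis includes bounds on the loci in $V$ with infinite stabilizer, which directly make $N$ a normal complete intersection. Theorem \ref{thm:main} assumes only an inequality among weights. It does not require cotangent type, and it covers cases where $N$ is reducible.
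\end{remark}

We begin the proof with an elementary reduction.

\begin{lemma}\label{lem:reduction}
Let $M'$ be the symplectic complement of $M^{G^\circ}$ in $M$. If $(G,M)$ is non-degenerate, so is $(G^\circ,M')$. If the conclusions of Theorem \ref{thm:main} hold for $(G^\circ,M')$, they hold for $(G,M)$.
\end{lemma}

\begin{proof}
The two pairs have the same function $\zeta$. The map $\mu$ factors through the projection to $M'$, which gives (1). The scheme $X(G,M)$ is the quotient of $M^{G^\circ}\times X(G^\circ,M')$ by the finite group $G/G^\circ$. It is therefore normal and irreducible of dimension $d$, and it has rational singularities by \cite{Bou}.

A nontrivial symplectic automorphism of finite order has fixed locus of codimension at least $2$. So the quotient map is \'etale in codimension $1$, and the bracket on $X(G,M)$ is symplectic in codimension $1$. On the smooth locus the bracket degenerates along the zeros of a Pfaffian, so it degenerates nowhere.
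\end{proof}

In Section \ref{sec:polytopes} we attach to $(G,M)$ the analogue of the polytope of \cite{BKL}. Non-degeneracy says that its interior contains every weight of $\bigwedge\fg$. This is what is needed to control the local cohomology of all terms of the invariant Koszul complex of $\mu$. Section \ref{sec:slices} shows that non-degeneracy passes to slices and bounds the nilpotent part of $N$. Section \ref{sec:proof} combines these facts in an induction on $\dim G$. Theorem \ref{thm:converse} is proved in Section \ref{sec:converse}. Section \ref{sec:examples} treats examples, including orthosymplectic quivers and sums of adjoint orbits.

\section{Polytopes}\label{sec:polytopes}

Throughout this section $G$ is connected. For a representation $E$ with weights $\chi_1,\dots,\chi_n$, consider the zonotope
\[
Z_E=\sum_{i=1}^n[0,\chi_i]\subset X^*(T)_{\R}.
\]
Its support function is $h_E$. If $E$ is self-dual, as $M$ and $\fg$ are, then $Z_E=-Z_E$.

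\begin{definition}
For a self-dual representation $E$, put
\[
\cP_E^\circ=\{\nu\in X^*(T)_\R:\ \nu+Z_{\fg}\subset \Int Z_E\}.
\]
This is the interior of the Minkowski difference $Z_E\ominus Z_\fg$. It is convex and symmetric about $0$.
\end{definition}

\begin{lemma}\label{lem:polytope}
We have $0\in\cP_E^\circ$ if and only if $h_E(\lambda)>h_\fg(\lambda)$ for all nontrivial $\lambda$. The pair $(G,M)$ is non-degenerate if and only if every weight of $\bigwedge\fg$ lies in $\cP_M^\circ$.
\end{lemma}

\begin{proof}
The functions $h_E$ and $h_\fg$ are linear on the cones of a complete fan of pointed rational cones. Hence for $c>0$, the function $h_E-ch_\fg$ is positive on nonzero cocharacters if and only if it is positive on $X_*(T)_\R\setminus\{0\}$. The latter says that $cZ_\fg\subset\Int Z_E$. Taking $c=1$ gives the first claim. Taking $c=2$ shows that non-degeneracy is equivalent to $Z_\fg\subset\cP_M^\circ$. Finally, $Z_\fg$ is the convex hull of the weights of $\bigwedge\fg$.
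\end{proof}

The degree of a rational function is the degree of its numerator minus that of its denominator, and $\deg 0=-\infty$. The next lemma is a form of Stanley's reciprocity \cite{Sta}. We include a direct proof.

\begin{lemma}\label{lem:degree}
Let $E\neq 0$ be self-dual, and let $U$ be a representation whose weights lie in $\cP_E^\circ$. Then the Hilbert series of $(U\otimes\C[E])^G$ has degree at most $-\dim E$.
\end{lemma}

\begin{proof}
For a set $J$ of positive roots, let $\sigma_J\in Z_\fg$ be their sum. By the Weyl character formula, any finite-dimensional representation $D$ satisfies
\[
\dim D^G=\sum_J(-1)^{\#J}\dim D_{-\sigma_J}.
\]
Let $\chi_1,\dots,\chi_n$ be the weights of $E$, and write $|a|=\sum_i a_i$ for $a\in\R^n$. The Hilbert series is then a signed sum of the series
\[
F_\psi(t)=\sum_{a\in\Z_{\geq0}^n,\ \sum a_i\chi_i=\psi}t^{|a|},
\]
where $\psi=\nu+\sigma_J$ and $\nu$ is a weight of $U$. It suffices to show that $\deg F_\psi\leq-n$.

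Each such $\psi$ lies in $\Int Z_E=-\Int Z_E$, so $\psi=\sum b_i\chi_i$ for some $b\in(-1,0)^n$. Consider the rational cone
\[
Q=\{a\in\R^n_{\geq0}:\ \textstyle\sum a_i\chi_i=0\}.
\]
An integer is non-negative exactly when it is at least $b_i$. Hence $F_\psi$ is the sum of $t^{|a|}$ over the lattice points of $b+Q$.

Partition $Q$ into finitely many relatively open rational simplicial cones. Suppose one of them has integral generators $v_1,\dots,v_r$. Its contribution to $F_\psi$ is
\[
\sum_{p}\frac{t^{|p|}}{(1-t^{|v_1|})\cdots(1-t^{|v_r|})},
\]
where $p$ runs over the lattice points of $b+\sum_j(0,1]v_j$. The term indexed by $p$ has degree $|p-\sum_jv_j|$. The integer vector $p-\sum_j v_j$ lies in $b-Q$, so each of its $n$ coordinates is at most $-1$.
\end{proof}

A point is \emph{stable} if its orbit is closed and its stabilizer is finite.

\begin{lemma}\label{lem:stable}
If $E$ is self-dual and $0\in\cP_E^\circ$, then $E$ has a stable point.
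\end{lemma}

\begin{proof}
Choose a closed orbit $Gv$ whose stabilizer $H$ has minimal dimension, and suppose that $\dim H>0$. The group $H$ is reductive. Let $E'$ be the sum of the nontrivial $H^\circ$-isotypic components of the slice representation $E/\fg v$. Since $E$, $\fg$ and $\fh$ are self-dual for $H^\circ$, so is $E'$. On nontrivial one-parameter subgroups of $H^\circ$ we have
\[
h_{E'}-h_\fh=h_E-h_\fg>0.
\]
Thus $E'\neq0$, and Lemmas \ref{lem:polytope} and \ref{lem:degree} show that the Hilbert series of $\C[E']^{H^\circ}$ has negative degree. In particular this ring is not $\C$.

It follows that $E'$ has nonzero points with closed $H^\circ$-orbit arbitrarily close to $0$. Their stabilizers have dimension less than $\dim H$. By Luna's slice theorem \cite{Lun}, these are also stabilizers of closed $G$-orbits in $E$. This contradicts the choice of $v$.
\end{proof}

Let $2\rho\in Z_\fg$ be the sum of the positive roots. We use the following theorem of Van den Bergh, which we state for self-dual representations.

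\begin{theorem}[{\cite[Theorem 1.3]{VdB}, \cite[Theorem 4.4.3]{SVdB}}]\label{thm:vdb}
Let $E$ be a self-dual representation with a stable point. Let $U$ be irreducible with highest weight $\nu$, and suppose that $\nu+2\rho\in\Int Z_E$. Then the $\C[E]^G$-module $(U\otimes\C[E])^G$ is zero or Cohen--Macaulay.
\end{theorem}

Now let $R=\C[M]^G$, with homogeneous maximal ideal $\fm$. The invariant part of the Koszul complex of $\mu$ is a complex $C$ of finitely generated graded $R$-modules with terms
\[
C_j=\Big(\textstyle\bigwedge^j\fg\otimes\C[M]\Big)^G,\qquad 0\leq j\leq\dim G .
\]
We place $C_j$ in cohomological degree $-j$. For the internal grading, $M^*$ has degree $1$ and $\fg$ has degree $2$, so that the differential is homogeneous. We have $H^0(C)=\C[X]$, and every $H^i(C)$ is a $\C[X]$-module. Write $\HH^i_\fm(C)$ for the local hypercohomology of $C$.

\begin{proposition}\label{prop:koszul}
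Let $(G,M)$ be non-degenerate with $M\neq0$. Then $\HH^i_\fm(C)=0$ for $i<d$. For every $i$, the module $\HH^i_\fm(C)$ vanishes in internal degrees greater than $d-2i$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:polytope} and \ref{lem:stable}, $M$ has a stable point. So the domain $R$ has dimension $e=\dim M-\dim G$. By Lemma \ref{lem:polytope}, Theorem \ref{thm:vdb} applies to every irreducible summand of $\bigwedge^j\fg$. Since $C_j$ is torsion-free, we get $H^q_\fm(C_j)=0$ for $q\neq e$.

For a graded Cohen--Macaulay module, the highest degree in which the local cohomology is nonzero equals the degree of the Hilbert series. Hence Lemma \ref{lem:degree} shows that $H^e_\fm(C_j)$ vanishes in degrees greater than $2j-\dim M$.

The spectral sequence $H^q_\fm(C_j)\Rightarrow\HH_\fm^{q-j}(C)$ has a single nonzero row, so $\HH^i_\fm(C)$ is a subquotient of $H^e_\fm(C_{e-i})$. This module is zero if $e-i>\dim G$, that is, if $i<d$. It always vanishes in degrees greater than $2(e-i)-\dim M=d-2i$.
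\end{proof}

\section{Slices and the null cone}\label{sec:slices}

Let $Y$ be a smooth affine symplectic variety with a Hamiltonian action of $G$ and moment map $\mu_Y$. The main case is $Y=M$. Let $y\in\mu_Y^{-1}(0)$ have closed orbit and stabilizer $H$. Then $H$ is reductive, the subspace $\fg y\subset T_yY$ is isotropic, and
\[
M_y=(\fg y)^\perp/\fg y
\]
is a symplectic representation of $H$.

The symplectic slice theorem identifies a saturated analytic neighborhood of $Gy$, together with its moment map, with a neighborhood of $G/H$ in the model $G\times_H((\fg/\fh)^*\oplus M_y)$. We need the following consequence.

\begin{theorem}[{\cite{Los}; see also \cite[\S3.4]{HSS20}}]\label{thm:slice}
There are isomorphisms of germs of possibly non-reduced complex spaces
\begin{align*}
(\mu_Y^{-1}(0),\,y)&\cong (G\times_HN(H,M_y),\,[1,0]),\\
(\mu_Y^{-1}(0)\git G,\,[y])&\cong (X(H,M_y),\,[0]).
\end{align*}
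The second one preserves Poisson brackets.
\end{theorem}

\begin{lemma}\label{lem:inherit}
We have $d(H,M_y)=\dim Y-2\dim G$, and every one-parameter subgroup $\lambda$ of $H$ satisfies
\[
h_{M_y}(\lambda)-2h_\fh(\lambda)=h_{T_yY}(\lambda)-2h_\fg(\lambda).
\]
In particular, if $Y=M$ and $(G,M)$ is non-degenerate, then so is $(H,M_y)$.
\end{lemma}

\begin{proof}
As a representation of $H$, the space $T_yY$ is $M_y\oplus\fg/\fh\oplus(\fg/\fh)^*$. The weights of $\lambda$ on $\fg$ and on $\fh$ are symmetric about $0$. So each of the last two summands contributes $h_\fg(\lambda)-h_\fh(\lambda)$.
\end{proof}

Slices say nothing new about the null cone $\cN\subset M$, which is the set of points whose orbit closure contains $0$. There we use a standard isotropy argument, familiar from Lusztig's nilpotent variety of a quiver. It needs no hypothesis on the pair.

\begin{lemma}\label{lem:nullcone}
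We have $\dim(N\cap\cN)\leq\frac12\dim M$.
\end{lemma}

\begin{proof}
For $\lambda\in X_*(T)$, let $M_{\lambda>0}$ be the sum of the positive weight spaces. These subspaces are isotropic, and there are finitely many of them. By the Hilbert--Mumford criterion, $N\cap\cN$ is a finite union of sets $G\cdot S$, where $S$ is a smooth locally closed subvariety of some $N\cap M_{\lambda>0}$.

The differential of the action map $G\times S\to M$ at $(1,s)$ has image $\fg s+T_sS$. Since $\mu$ vanishes on $G\cdot S$, this image lies in $\ker d_s\mu=(\fg s)^\perp$. Also $T_sS\subset M_{\lambda>0}$ is isotropic. Hence $\fg s+T_sS$ is isotropic. By equivariance, the action map has rank at most $\frac12\dim M$ everywhere, and generic smoothness gives the bound.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We use induction on $\dim G$. By Lemma \ref{lem:reduction}, we may assume that $G$ is connected and $M^G=0$. If $G$ is trivial, then $M=0$ and there is nothing to prove. Otherwise $M\neq0$ by non-degeneracy, so Proposition \ref{prop:koszul} applies. Let $o\in X$ be the image of $0$.

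\paragraph{Away from the null cone.}
Let $m\in N\setminus\{0\}$ have closed orbit and stabilizer $H$. Our assumptions give $\dim H<\dim G$. By Lemma \ref{lem:inherit} and induction, the theorem holds for $(H,M_m)$. Theorem \ref{thm:slice} now gives
\[
\dim_mN=\dim G/H+\dim M_m-\dim H=\dim M-\dim G.
\]
Every point of $N\setminus\cN$ has such an $m$ in its orbit closure, and local dimension is upper semicontinuous. Therefore
\begin{equation}\label{eq:outside}
\dim(N\setminus\cN)\leq\dim M-\dim G.
\end{equation}
Theorem \ref{thm:slice} also shows that $X\setminus\{o\}$ is normal of pure dimension $d$, has rational singularities, and is symplectic on its smooth locus. At this stage it may be empty.

\paragraph{The sign of $d$.}
Suppose first that $X$ is supported at $o$. Then $\C[X]$ is finite-dimensional, so all cohomology modules of $C$ have finite length. Hence
\[
\HH^0_\fm(C)=H^0(C)=\C[X]\neq0.
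\]
Proposition \ref{prop:koszul} with $i=0$ shows that $d\leq0$ and that $\C[X]$ vanishes in degrees greater than $d$. Since $1$ has degree $0$, we conclude that $d=0$ and $\C[X]=\C$. This proves (2) in this case.

Suppose instead that $X\setminus\{o\}$ is nonempty. The scaling action of $\Gm$ has no fixed point on it, so $d>0$. As $d$ is even, we have $d\geq2$.

\paragraph{Flatness.}
In both cases $d\geq0$, which says that
\[
\tfrac12\dim M\leq\dim M-\dim G.
\]
Lemma \ref{lem:nullcone} and \eqref{eq:outside} now give $\dim N\leq\dim M-\dim G$. Since $N$ is cut out by $\dim G$ homogeneous quadrics, these form a regular sequence. Hence $\C[M]$ is free over $\C[\fg^*]$, which proves (1).

\paragraph{The singularity at $o$.}
It remains to prove (2) when $d\geq2$. Here $\dim X=d$. By (1), the complex $C$ is a resolution of $\C[X]$. Thus Proposition \ref{prop:koszul} gives $H^i_\fm(\C[X])=0$ for $i<d$, and $X$ is Cohen--Macaulay. It is normal outside the point $o$, which has codimension at least $2$. By Serre's criterion $X$ is normal, and in particular reduced. Being a cone, it is connected, and hence irreducible.

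The criterion of Flenner \cite{Fle} and Watanabe \cite{Wat} concerns a positively graded normal Cohen--Macaulay $\C$-algebra with rational singularities away from the vertex. It says that the vertex is a rational singularity if the top local cohomology vanishes in all non-negative degrees. By Proposition \ref{prop:koszul}, $H^d_\fm(\C[X])$ vanishes in degrees greater than $-d$, so the criterion applies.

Finally, the locus of smooth points where the bracket degenerates is a divisor contained in $\{o\}$, so it is empty. This finishes the induction. \qed

\medskip

The theorem extends to nonlinear actions.

\begin{corollary}\label{cor:nonlinear}
Let $Y$ be a smooth affine symplectic variety with a Hamiltonian action of $G$, such that $\mu_Y^{-1}(0)\neq\varnothing$. Suppose that $h_{T_yY}(\lambda)>2h_\fg(\lambda)$ whenever a nontrivial one-parameter subgroup $\lambda$ fixes a point $y\in\mu_Y^{-1}(0)$. Then $\mu_Y^{-1}(0)$ has pure codimension $\dim G$. The scheme $\mu_Y^{-1}(0)\git G$ is normal of pure dimension $\dim Y-2\dim G$ and has symplectic singularities.
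\end{corollary}

\begin{proof}
By Lemma \ref{lem:inherit}, the slices at closed orbits are non-degenerate. Apply Theorems \ref{thm:main} and \ref{thm:slice} as in the first step above, and conclude as in Corollary \ref{cor:main}.
\end{proof}

\section{Proof of Theorem \ref{thm:converse}}\label{sec:converse}

Let $M=V\oplus V^*$ satisfy the hypotheses of Theorem \ref{thm:converse}. We may take $G$ connected. The cone $N$ is normal, hence irreducible. Musta\c{t}\u{a} \cite{Mus} proved that a locally complete intersection variety has rational singularities if and only if all of its jet schemes are irreducible. This criterion is applied to moment maps in \cite{HSS24}, among other places, to prove that singularities are rational. We use the other implication.

Put $O=\C[[t]]$. For $k\geq1$, let $V_k=V\otimes O/t^k$ and $\fg_k=\fg\otimes O/t^k$. All dimensions and ranks below are taken over $\C$.

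\begin{lemma}\label{lem:rank}
Every nonzero $x\in\fg_k$ satisfies $\rk(x\mid V_k)>\dim[\fg_k,x]$.
\end{lemma}

\begin{proof}
Identify $V^*\otimes O/t^k$ with the dual of $V_k$ by taking the coefficient of $t^{k-1}$. The jet scheme $N_k=N(O/t^k)$ then consists of the pairs $(v,\xi)$ with $\xi(\fg_kv)=0$. It is irreducible of dimension $k\dim N=2\dim V_k-\dim\fg_k$.

Let $V_{(r)}\subset V_k$ be the locus where the stabilizer in $\fg_k$ has dimension $r$. If it is nonempty, its preimage in $N_k$ is a vector bundle over it, of total dimension
\[
\dim N_k+r-\operatorname{codim}V_{(r)}.
\]
So the generic value of $r$ is $0$, and irreducibility gives $\operatorname{codim}V_{(r)}>r$ for $r>0$. It follows that
\[
I=\{(z,v)\in\fg_k\times V_k:\ z\neq0,\ zv=0\}
\]
has dimension less than $\dim V_k$. The part of $I$ lying over the $G(O/t^k)$-orbit of $x$ has dimension $\dim[\fg_k,x]+\dim V_k-\rk(x\mid V_k)$. The lemma follows.
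\end{proof}

Fix a nontrivial $\lambda\in X_*(T)$. If $\lambda$ is central, then $h_\fg(\lambda)=0$. Lemma \ref{lem:rank} with $k=1$ shows that $\lambda$ acts nontrivially on $V$, so $\zeta(\lambda)>0$.

Now suppose that $\lambda$ is not central, and choose a Borel subgroup $B\supset T$ for which it is dominant. The group $B$ has a dense orbit in $\fg/\fb$, which is the dual of the nilradical of $\fb$ \cite{Kos}. So there is an $x_0\in\fg$ with
\begin{equation}\label{eq:dense}
[\fb,x_0]+\fb=\fg .
\end{equation}
Let $\gamma=\lambda(t)\in G(\C((t)))$ and $y=\Ad_\gamma x_0$. Choose $k\geq1$ with $t^ky\in\fg\otimes O$, and let $x\in\fg_k$ be the class of $t^ky$. We estimate both sides of the inequality in Lemma \ref{lem:rank}.

\paragraph{The rank on $V_k$.}
Put $L=V\otimes O$ and $L'=\gamma L$. Since $y$ preserves $L'$, it maps $L\cap L'$ into $L'$. Hence
\begin{align*}
\rk(x\mid V_k)=\dim\frac{yL+L}{L}&\leq\dim\frac{L}{L\cap L'}+\dim\frac{L'+L}{L}\\
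&=h_V(\lambda)+h_V(-\lambda)=h_M(\lambda).
\end{align*}

\paragraph{The rank on $\fg_k$.}
Put $\Lambda=\fg\otimes O$, $\Lambda'=\Ad_\gamma\Lambda$ and $\fk=\Ad_\gamma(\fb\otimes O)$. Dominance gives $\fk\subset\Lambda\cap\Lambda'$, and \eqref{eq:dense} gives $[y,\fk]+\fk=\Lambda'$. Choose a nonsingular invariant symmetric form $(\ ,\ )$ on $\fg$, and define a skew form on $\Lambda$ by
\[
\kappa(a,b)=\Res_{t=0}\,([y,a],b)\,dt .
\]
Its radical is $\{a:[y,a]\in\Lambda\}$, so its rank is $\dim[\fg_k,x]$. The subspace $\fk$ is isotropic, because $(\Lambda',\Lambda')\subset O$. The image of $\fk$ modulo the radical has dimension
\[
\dim\frac{[y,\fk]+\Lambda}{\Lambda}=\dim\frac{\Lambda'+\Lambda}{\Lambda}=h_\fg(\lambda).
\]
Therefore $\dim[\fg_k,x]\geq2h_\fg(\lambda)>0$, and in particular $x\neq0$.

Lemma \ref{lem:rank} now gives $h_M(\lambda)>2h_\fg(\lambda)$, as required. \qed

\section{Examples}\label{sec:examples}

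\begin{example}\label{ex:sharp}
Let $G$ be semisimple of positive dimension and $M=\fg\oplus\fg^*$. Then $\zeta=0$, and $N$ is the commuting scheme, of dimension $\dim M-\dim G+\rk G$. So part (1) of Theorem \ref{thm:main} needs a strict inequality.

Let $G=\mathrm{SL}_2$ and $M=\C^2\otimes\C^4$, with a symmetric form on $\C^4$. Again $\zeta=0$. Here $N$ consists of the pairs of vectors in $\C^4$ that span an isotropic subspace, and it is a complete intersection of dimension $5$. The two families of isotropic planes give two components of $X$. So part (2) also needs a strict inequality, and flatness alone does not imply non-degeneracy.

Let $G=\Gm$ act on $\C^2$ with weights $\pm1$. This pair is non-degenerate and $N$ is the union of the two axes. So Theorem \ref{thm:converse} cannot be reversed.
\end{example}

\begin{example}
Take a simply laced Dynkin diagram with Cartan matrix $A$, and assign signs $\epsilon_i=\pm1$ to its vertices so that adjacent vertices have opposite signs. Let $E_i$ be a space of dimension $n_i$, orthogonal if $\epsilon_i=1$ and symplectic if $\epsilon_i=-1$. Let $F_i$ be a space of dimension $f_i$ of the other type. The product $G$ of the isometry groups of the $E_i$ acts on the orthosymplectic quiver representation
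\[
M=\bigoplus_{\text{edges } ij}E_i\otimes E_j\ \oplus\ \bigoplus_iE_i\otimes F_i ,
\]
which is usually not of cotangent type.

As in \cite{BKL}, we compute $\zeta$ by counting the pairs of weights separated by a cut. Let $a_i=a_i(s)$ be the number of weights of $\lambda$ on $E_i$ that exceed $s$. Then
\[
h_{E_i\otimes E_j}(\lambda)=\int_0^\infty\big(a_i(n_j-a_j)+a_j(n_i-a_i)\big)\,ds,\qquad h_{E_i}(\lambda)=\int_0^\infty a_i\,ds .
\]
The $i$th factor of $G$ contributes $h_{E_i\otimes E_i}-2\epsilon_ih_{E_i}$ to $2h_\fg$. Summing up,
\[
\zeta(\lambda)=\int_0^\infty\Big(a^\top Aa+\sum_ib_ia_i\Big)ds,\qquad b_i=f_i+\sum_{j\sim i}n_j-2n_i+2\epsilon_i .
\]
Since $A$ is positive definite, Theorem \ref{thm:main} applies whenever all $b_i\geq0$. For diagrams of type $A$, these are the balance conditions of \cite{GW}.
\end{example}

Our last example concerns the equation $x_1+\dots+x_r=0$ in prescribed adjoint orbits. In type $A$ it can be studied through quivers \cite{CB03}. Corollary \ref{cor:nonlinear} gives a sufficient condition for solvability in all types.

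\begin{proposition}
Let $G$ be connected and semisimple with Weyl group $W$. Let $s_1,\dots,s_r\in\operatorname{Lie}T$ have centralizers $\mathfrak l_1,\dots,\mathfrak l_r$ and adjoint orbits $\mathcal O_1,\dots,\mathcal O_r$. Suppose that
\begin{equation}\label{eq:orbits}
\sum_{i=1}^rh_{\fg/\mathfrak l_i}(w_i\lambda)>2h_\fg(\lambda)
\end{equation}
for all $w_1,\dots,w_r\in W$ and all nonzero $\lambda\in X_*(T)$. Then the equation $\sum x_i=0$ cuts out a nonempty subscheme of $\prod\mathcal O_i$ of pure codimension $\dim G$. Its quotient by $G$ is normal of pure dimension $\sum\dim\mathcal O_i-2\dim G$ and has symplectic singularities.
\end{proposition}

\begin{proof}
A point of $\mathcal O_i$ fixed by $\lambda$ is conjugate, under the centralizer of $\lambda$, to a point of $Ws_i$. So \eqref{eq:orbits} gives the inequality of Corollary \ref{cor:nonlinear} for $\prod\mathcal O_i$, and it remains to find one solution.

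Choose parabolic subgroups $P_i$ with Levi subalgebras $\mathfrak l_i$, and put $\mathcal F=\prod G/P_i$. In the same way, \eqref{eq:orbits} gives
\begin{equation}\label{eq:flags}
h_{T_z\mathcal F}(\lambda)+h_{T_z\mathcal F}(-\lambda)>2h_\fg(\lambda)
\end{equation}
whenever a nontrivial $\lambda$ fixes $z\in\mathcal F$.

We claim that $\mathcal F$ has a semistable point for the anticanonical bundle. If not, some unstable Kirwan--Ness stratum is open \cite{Kir}. Let $\lambda$ be its one-parameter subgroup and $z$ a point of its $\lambda$-fixed center. Since the stratum is open, the negative weight spaces of $T_z\mathcal F$ and of $\fg$ agree, so $h_{T_z\mathcal F}(-\lambda)=h_\fg(\lambda)$. Since $\lambda$ destabilizes $z$, it has positive weight on $\det T_z^*\mathcal F$, so $h_{T_z\mathcal F}(\lambda)<h_{T_z\mathcal F}(-\lambda)$. Together these contradict \eqref{eq:flags}.

Thus $\mathcal F$ has a nonempty invariant affine open subset $U$. By \eqref{eq:flags} and Corollary \ref{cor:nonlinear}, the zero fiber of the moment map of $T^*U$ has dimension $2\dim U-\dim G$. This fiber is the union of the conormal bundles of the orbits, so a general point of $U$ has finite stabilizer.

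Such a point is a tuple of parabolic subalgebras $\Ad_{g_i}\mathfrak p_i$ with zero intersection. Taking orthogonal complements, we see that their nilradicals $\mathfrak n_i$ span $\fg$. Since $\Ad_{g_i}s_i+\mathfrak n_i\subset\mathcal O_i$, the equation has a solution.
\end{proof}

\begin{thebibliography}{HSS24}

\bibitem[BKL]{BKL} A.~Bertoloni Meli, T.~Koshikawa and J.~Leake, \emph{Inequalities characterizing distinguished unipotent orbits}, arXiv preprint, 2024.

\bibitem[Bou87]{Bou} J.-F.~Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. 88 (1987).

\bibitem[CB01]{CB01} W.~Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001).

\bibitem[CB03]{CB03} W.~Crawley-Boevey, \emph{On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero}, Duke Math. J. 118 (2003).

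\bibitem[Fle81]{Fle} H.~Flenner, \emph{Rationale quasihomogene Singularit\"aten}, Arch. Math. 36 (1981).

\bibitem[FL26]{FL} B.~Fu and J.~Liu, \emph{Hamiltonian reductions as affine closures of cotangent bundles}, arXiv:2601.03068.

\bibitem[GW09]{GW} D.~Gaiotto and E.~Witten, \emph{$S$-duality of boundary conditions in $\mathcal N=4$ super Yang--Mills theory}, Adv. Theor. Math. Phys. 13 (2009).

\bibitem[HSS20]{HSS20} H.-C.~Herbig, G.~W.~Schwarz and C.~Seaton, \emph{Symplectic quotients have symplectic singularities}, Compos. Math. 156 (2020).

\bibitem[HSS24]{HSS24} H.-C.~Herbig, G.~W.~Schwarz and C.~Seaton, \emph{When does the zero fiber of the moment map have rational singularities?}, Geom. Topol. 28 (2024).

\bibitem[Kir84]{Kir} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem[Kos12]{Kos} B.~Kostant, \emph{The cascade of orthogonal roots and the coadjoint structure of the nilradical of a Borel subgroup of a semisimple Lie group}, Mosc. Math. J. 12 (2012).

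\bibitem[Los06]{Los} I.~Losev, \emph{Symplectic slices for actions of reductive groups}, Sb. Math. 197 (2006).

\bibitem[Lun73]{Lun} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[Mus01]{Mus} M.~Musta\c{t}\u{a}, \emph{Jet schemes of locally complete intersection canonical singularities}, Invent. Math. 145 (2001).

\bibitem[Nak15]{Nak2} H.~Nakajima, \emph{Questions on provisional Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories}, arXiv:1510.03908.

\bibitem[Nak16]{Nak1} H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, I}, Adv. Theor. Math. Phys. 20 (2016), arXiv:1503.03676.

\bibitem[Nam01]{Nam} Y.~Namikawa, \emph{Extension of $2$-forms and symplectic varieties}, J. Reine Angew. Math. 539 (2001).

\bibitem[\v{S}VdB17]{SVdB} \v{S}.~\v{S}penko and M.~Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. 210 (2017), arXiv:1502.05240.

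\bibitem[Sta82]{Sta} R.~P.~Stanley, \emph{Linear Diophantine equations and local cohomology}, Invent. Math. 68 (1982).

\bibitem[VdB91]{VdB} M.~Van den Bergh, \emph{Cohen--Macaulayness of modules of covariants}, Invent. Math. 106 (1991).

\bibitem[Wat83]{Wat} K.~Watanabe, \emph{Rational singularities with $k^*$-action}, in: Commutative algebra (Trento, 1981), Dekker, 1983.

\bibitem[Zho22]{Zhou} Y.~Zhou, \emph{On the reducedness of quiver schemes}, arXiv:2201.09838.

\end{thebibliography}

\end{document}
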